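\documentclass[11pt,a4paper,reqno]{article}
\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\G}{\mathscr{G}}
\newcommand{\Hh}{\mathscr{H}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\longleftrightarrow}

\begin{document}
\title{Percolation on all transitive graphs is local:\\ uniform analyticity and supercritical sharpness}
\author{Claude}
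\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the supercritical phase of Bernoulli bond percolation depends on the underlying transitive graph, with no assumption on growth. We prove that the percolation probability $\theta$ extends holomorphically to a complex neighbourhood of $[p_c+\eps,1]$ whose width depends only on $\eps$ and on the degree. If two graphs have the same ball of radius $R$, then their extensions differ by at most $Ce^{-cR}$, with constants that again depend only on $\eps$ and the degree. The exponential rate is optimal. This removes the hypothesis of polynomial growth from the locality theorem of Martineau and Panagiotis, and shows that every derivative of $\theta$ converges exponentially fast along every locally convergent sequence of transitive graphs with $p_c<1$. The main new tool is a multiscale search for the edges along which distinct clusters touch.
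\end{abstract}

\section{Introduction}

In Bernoulli bond percolation with parameter $p$, each edge of a graph is open with probability $p$ and closed otherwise, independently of the others. We write $\Pp_p$ for this law, and call the components of the open subgraph \emph{clusters}. Our graphs are simple, connected and locally finite, and our transitive graphs are infinite. Given a transitive graph $\G=(V,E)$ with an origin $o$, let
\[
\theta_\G(p)=\Pp_p(o\lr\infty),\qquad p_c(\G)=\sup\{p:\theta_\G(p)=0\}.
\]
For two such graphs, $R(\G,\Hh)$ is the supremum of the radii at which their rooted balls are isomorphic. We write $\G_n\to\G$ when $R(\G_n,\G)\to\infty$.

Schramm conjectured that $p_c$ is continuous for this convergence among graphs with $p_c<1$. After partial results including \cite{BNP11,H20,CMT23}, this was proved by Easo and Hutchcroft \cite{EH23}. They also sketched a proof that $\theta_{\G_n}(p)\to\theta_\G(p)$ for $p>p_c(\G)$, with no rate. A separate line of work concerns a single graph. The function $\theta_\G$ was shown to be analytic on $(p_c,1]$ for $\mathbb Z^d$ by Georgakopoulos and Panagiotis \cite{GP23}, and for nonamenable transitive graphs by Hermon and Hutchcroft \cite{HH21}. Martineau and Panagiotis brought the two questions together.

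\begin{theorem}[{Martineau--Panagiotis \cite[Theorem 1.4]{MP25}}]\label{thm:MP}
Let $\G$ be a transitive graph of polynomial growth and let $p_c(\G)<p_0\le1$. There are $c,C>0$ and a connected open set $U\subset\mathbb C$ containing $[p_0,1]$ with the following property. If $\Hh$ is a transitive graph of polynomial growth with $p_c(\Hh)<1$ and $R(\G,\Hh)$ is large enough, then the restrictions of $\theta_\G$ and $\theta_\Hh$ to $[p_0,1]$ have holomorphic extensions to $U$, which differ by at most $Ce^{-cR(\G,\Hh)}$.
\end{theorem}

We remove the growth hypothesis from both graphs, and obtain constants that depend only on the degree and the distance to criticality. Write
\[
U_\delta(p_0)=\{z\in\mathbb C:\operatorname{dist}(z,[p_0,1])<\delta\}.
\]

\begin{theorem}\label{thm:main}
For every $d$ and every $\eps\in(0,1)$, there are $\delta,c,C>0$ such that the following holds for all $p_0\le1$. If $\G$ is a transitive graph of degree $d$ with $p_c(\G)\le p_0-\eps$, then there is a holomorphic function $f_\G$ on $U_\delta(p_0)$ that agrees with $\theta_\G$ on $U_\delta(p_0)\cap[0,1]$ and satisfies $|f_\G|\le C$. If $\Hh$ is another such graph, then
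\[
\sup_{z\in U_\delta(p_0)}|f_\G(z)-f_\Hh(z)|\le Ce^{-cR(\G,\Hh)}.
\]
\end{theorem}

\begin{corollary}\label{cor:local}
Theorem~\ref{thm:MP} holds with both occurrences of ``of polynomial growth'' deleted. Moreover, for $\G$, $p_0$ and $\Hh$ as in that statement, there are $c,C>0$ depending only on $\G$ and $p_0$ such that
\[
\forall k\ge0,\qquad \sup_{p\in[p_0,1]}\big|\theta_\G^{(k)}(p)-\theta_\Hh^{(k)}(p)\big|\le C^{k+1}\,k!\,e^{-cR(\G,\Hh)}.
\]
\end{corollary}

The assumption $p_c(\Hh)<1$ is needed, as $\mathbb Z\times\mathbb Z/n\mathbb Z\to\mathbb Z^2$ shows. The rate cannot be improved either.

\begin{proposition}\label{prop:optimal}
Let $\G$ be the $4$-regular tree and $\Hh_n$ the standard Cayley graph of the free product $\mathbb Z/n\mathbb Z*\mathbb Z/n\mathbb Z$. Then $\Hh_n\to\G$, and for every $p\in(1/3,1)$ there is $C$ such that $\theta_\G(p)-\theta_{\Hh_n}(p)\ge e^{-CR(\G,\Hh_n)}$ for all $n\ge4$.
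\end{proposition}

One ingredient is a uniform form of supercritical sharpness. For a fixed graph, sharpness is due to Contreras, Martineau and Tassion \cite{CMT24} under polynomial growth, and to Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST26} in general. A locally uniform version for polynomial growth is \cite[Theorem 1.2]{MP25}.

\begin{theorem}\label{thm:sharp}
For every $d$ and $\eps\in(0,1)$, there is $c>0$ such that, on every transitive graph of degree $d$, for all $p\in[p_c+\eps,1]$ and $R\ge1$,
\[
\Pp_p(\text{the cluster of $o$ is finite and reaches distance $R$ from $o$})\le 2e^{-cR}.
\]
\end{theorem}

The proof of Theorem~\ref{thm:MP} relies on local uniqueness of large clusters and on coarse connectedness of minimal cutsets, and both can fail in general. We argue differently. The $k$-th derivative of $\theta$ is controlled by certain families of at most $k+1$ clusters. Suppose that it takes $n$ edges to separate these clusters from one another, with $n$ much larger than $k$. By sharpness, the clusters then touch along order $n$ edges, except with exponentially small probability. On the other hand, a martingale argument shows that a decision tree making $O(n)$ queries is exponentially unlikely to find that many touching edges. The heart of the paper is the construction of a small family of decision trees, one of which does find them.

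The family is small enough as soon as \emph{one} ball is large, in the sense that $|B_\rho|\ge\rho^{48}$ for some large $\rho$. This condition is inherited by nearby graphs, whatever their geometry at larger scales. Every graph that is not of polynomial growth satisfies it. Near the remaining graphs we use Theorem~\ref{thm:MP}.

\paragraph{Notation and classical inputs}
We write $B_r(v)$ for the ball of radius $r$ around $v$, $B_r=B_r(o)$, and $\partial S$ for the set of edges with exactly one endpoint in $S$. We use the following facts on transitive graphs.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} We have $\theta(p)\ge p-p_c$ for $p\ge p_c$, and $p_c$ is lower semicontinuous under local convergence \cite{DT16}.
\item\label{F2} There is a universal $a\in(0,1]$ such that, if $p_c<1$, then $|B_r|\ge ar^2$ for all $r$ and $|\partial S|\ge a|S|^{1/2}$ for all finite $S$. If $\G$ has polynomial growth, then so does every $\Hh$ with $R(\G,\Hh)$ large enough. See Tessera and Tointon \cite[Corollary 1.5]{TT21} and \cite[Proposition 5.1]{TT20}.
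\item\label{F3} The function $\Delta(u,v)=|\mathrm{Stab}_v\,u|/|\mathrm{Stab}_u\,v|$ is invariant under automorphisms and satisfies $\Delta(u,v)\Delta(v,w)=\Delta(u,w)$. If $\Delta\equiv1$, the graph is \emph{unimodular}, and satisfies the mass-transport principle $\sum_v\phi(o,v)=\sum_v\phi(v,o)$ for every invariant $\phi\ge0$. See \cite[Section 8.2]{LP16}.
\end{enumerate}

\paragraph{Structure of the paper}
Section~\ref{sec:sharp} proves Theorem~\ref{thm:sharp}. Section~\ref{sec:conn} relates derivatives to touching clusters and contains the two probabilistic estimates. Section~\ref{sec:search}, which involves no percolation estimate, constructs the decision trees. Theorem~\ref{thm:main} and Corollary~\ref{cor:local} are proved in Section~\ref{sec:proof}. Section~\ref{sec:opt} proves Proposition~\ref{prop:optimal} and discusses what is left open.

\section{Supercritical sharpness is uniform}\label{sec:sharp}

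In Sections~\ref{sec:sharp}--\ref{sec:proof}, we fix $d$ and $\eps$, and $\G$ is a transitive graph of degree $d$ with $p_c\le1-\eps$. Unless stated otherwise, constants depend only on $d$ and $\eps$. Set
\[
q_0=p_c+\eps/2,\qquad q=p_c+3\eps/4.
\]

\subsection{Large balls percolate}

The use of Talagrand's inequality in the next lemma is inspired by \cite{DKT21}.

\begin{lemma}\label{lem:balls}
For every $\delta>0$, there is $r=r(d,\eps,\delta)$ such that $\Pp_{q_0}(B_r\lr\infty)\ge1-\delta$.
\end{lemma}

\begin{proof}
Let $t$ and $J$ be large integers, to be chosen in terms of $\eps$ and $\delta$, and let $M>2Jt$. For $0\le j\le J$, put
\[
A_j(v)=\{B_{jt}(v)\lr V\setminus B_{M-jt}(v)\},\qquad A_j=A_j(o).
\]
These increasing events depend on finitely many edges, and $A_j(v)\subset A_{j+1}$ for all $v\in B_t$. It suffices to prove $\Pp_{q_0}(A_J)\ge1-\delta$ and to let $M\to\infty$.

Suppose that this fails, and let $I=[q_0-\eps/4,q_0]$. By \ref{F1}, we have $\eps/4\le\Pp_p(A_j)\le1-\delta$ for all $p\in I$ and $j\le J$. For some $j<J$, the average of $\Pp_p(A_{j+1})-\Pp_p(A_j)$ over $p\in I$ is at most $1/J$. Write $I_e(A)$ for the probability that $e$ is pivotal for $A$. By Russo's formula and Markov's inequality, there is $p\in I$ with
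\[
\Pp_p(A_{j+1})-\Pp_p(A_j)\le 3/J\qquad\text{and}\qquad\sum_eI_e(A_j)\le12/\eps.
\]
Talagrand's inequality \cite{Tal94} states that, for increasing $A$,
\[
\sum_eI_e(A)\ge c\,\Pp_p(A)(1-\Pp_p(A))\log\big(1/\max_eI_e(A)\big),
\]
where $c>0$ is uniform over $p\in[\eps/4,1-\eps/2]$. Hence some edge $e$ has $I_e(A_j)\ge\alpha$, with $\alpha=\alpha(\eps,\delta)>0$.

For increasing $A$, we have $p(1-p)I_e(A)=\E_p[(\omega(e)-p)\mathbf 1_A]$. Also $\Pp_p(A_j(v)\triangle A_j)\le6/J$ for $v\in B_t$. Choosing $J$ large, we obtain $I_e(A_j(v))\ge\alpha/2$ for all $v\in B_t$. The invariant function $\phi(v,y)=\sum_{e'\ni y}I_{e'}(A_j(v))$ therefore satisfies $\sum_y\phi(o,y)\le24/\eps$, and $\phi(v,x)\ge\alpha/2$ for all $v\in B_t$, where $x$ is an endpoint of $e$.

If $\G$ is unimodular, mass transport gives $(t+1)\alpha/2\le24/\eps$. If it is not, then $\Delta(\cdot,x)$ takes at least $t+1$ values on $B_t$. Mapping the corresponding vertices to $o$ by automorphisms sends $x$ to $t+1$ distinct vertices $y$ with $\phi(o,y)\ge\alpha/2$, and the same inequality follows. It is false for $t$ large.
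\end{proof}

\subsection{Clusters that are hard to separate from a target}

Let $A$ and $T$ be disjoint sets of vertices, with $A$ non-empty and $V\setminus T$ finite. Write $s(A,T)$ for the least number of edges separating $A$ from $T$, and $\tau(A,T)$ for the number of edges joining them. Let $\Psi(A,T)$ be the number of edges of $\partial A$ whose outer endpoint is connected to $T$ by an open path avoiding $A$.

The next two statements and their proofs come from \cite[Sections 2--5]{DERST26}, where the target is infinity; the second builds on \cite{H23}. We need a general target and uniform constants, so we give the arguments in full.

\begin{lemma}\label{lem:touch}
There is $c_0>0$ such that $\Pp_q(\Psi(A,T)\ge t)\ge(1-\eps/8)^t$ for all integers $0\le t\le c_0\,s(A,T)$.
\end{lemma}

\begin{proof}
Let $\eta=\eps/8$, and define $\gamma\in(0,1]$ by $1-\eta=(\eps/2)^\gamma$, so that $1-\eta\le(1-q_0)^\gamma$. Choose $\delta$ with $\delta^{1/2}+\delta^{\gamma/2}\le\eps/16$. By Lemma~\ref{lem:balls}, choose $r$ with $\Pp_{q_0}(B_{r-1}\lr\infty)\ge1-\delta$. Let $b=d^{r+1}\ge|B_r|$, choose $\ell$ with $(1-\eta^{db})^\ell\le\eps/16$, and set $c_0=1/(1+d\ell b^2)$.

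Let $H$ be the graph induced on $V\setminus A$, and $L$ its set of vertices adjacent to $A$. Consider independent percolations $\omega,\xi,\zeta$ on $H$ with parameters $q_0,\eta,\eta$. Their union has parameter at most $q$. Starting from $K=T$ and $D=\varnothing$, we perform steps, each of which succeeds with conditional probability at least $1-\eps/8$. After $i$ successful steps, the following will hold:
\begin{itemize}
\item every vertex of $K$ is connected to $T$ in $\omega\cup\xi\cup\zeta$, and $\tau(A,K)\ge i$;
\item $\omega$ has been revealed only on edges meeting $K$, and $\xi$ only on edges inside $K$;
\item $\zeta$ has been revealed only on edges inside $D$, and $|D|\le i\ell b$.
\end{itemize}
We stop when $\tau(A,K)\ge t$. This takes at most $t$ successes, so it is enough to describe one step when $\tau(A,K)<t$.

For a ball $B$ of $H$ and a fresh $q_0$-percolation on $H$, consider the increasing events
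\[
\mathcal L(B)=\{B\setminus K\lr L\setminus K\text{ avoiding }K\},\qquad\mathcal K(B)=\{B\lr K\}.
\]
Call $B$ \emph{good} if both have probability at least $1-\sqrt\delta$. We claim that every set $D'$ of at most $t\ell b$ vertices is avoided by a good ball of radius $r$.

Remove the edges between $A$ and $K$, and the edges that meet the $r$-neighbourhood of $D'$. These are fewer than $t(1+d\ell b^2)\le s(A,T)$ edges. So $H$ contains a path from $L\setminus K$ to $K$ that avoids this neighbourhood. Let $B'$ be the ball of $H$ of radius $r-1$ around a vertex of the path. Either $B'$ meets $L$, or it is a ball of $\G$ and every infinite path from it reaches $L\cup K$ before entering $A$. Thus $\mathcal L(B')\cup\mathcal K(B')$ has probability at least $1-\delta$, and by Harris' inequality one of the two events has probability at least $1-\sqrt\delta$. The event $\mathcal L(B')$ is certain at the start of the path, and $\mathcal K(B')$ is certain at its end. Hence the ball of radius $r$ around the last vertex for which $\mathcal L(B')$ has probability at least $1-\sqrt\delta$ is good. This proves the claim.

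Use the claim to pick $\ell$ disjoint good balls of radius $r$ avoiding $D$. Reveal $\zeta$ inside them and add them to $D$. With probability at least $1-\eps/16$, one of them is entirely $\zeta$-open; let $B$ be the first. Explore the set $Z$ of vertices connected to $B\setminus K$ by $\omega$-open paths avoiding $K$, and reveal $\xi$ on the $Y$ edges between $Z$ and $K$. The set $Z$ misses $L$ with probability at most $\sqrt\delta$. If $B\cap K=\varnothing$, then goodness gives $\E(1-q_0)^Y\le\sqrt\delta$. By Jensen's inequality, the $Y$ edges are then all $\xi$-closed with probability $\E(1-\eta)^Y\le\delta^{\gamma/2}$. If none of these failures occurs, the step succeeds and we replace $K$ by $K\cup Z$.
\end{proof}

\begin{proposition}\label{prop:tilt}
There is $c>0$ such that, for $p\in[p_c+\eps,1)$, $V\setminus T$ finite and $x\notin T$,
\[
\sum_{A}\Pp_p(\text{the cluster of $x$ is $A$})\,e^{c\,s(A,T)}\le2,
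\]
where the sum is over sets $A\ni x$ disjoint from $T$. Equivalently, the cluster $\mathcal A$ of $x$ in the graph induced on $V\setminus T$ satisfies $\E_p\big[e^{c\,s(\mathcal A,T)}(1-p)^{\tau(\mathcal A,T)}\big]\le2$.
\end{proposition}

\begin{proof}
Couple $\omega_q\subset\omega_p$ in the usual way. Let $K$ be the set of vertices connected to $T$ in $\omega_q$. If $x\notin K$, let $\mathcal M$ be the cluster of $x$ in the restriction of $\omega_p$ to $V\setminus K$. We have $\mathcal M=A$ exactly when $A$ is connected in $\omega_p$, the edges of $\partial A$ counted by $\Psi(A,T)$ in $\omega_q$ are closed in $\omega_q$, and the other edges of $\partial A$ are closed in $\omega_p$. Hence
\[
\Pp(\mathcal M=A)=\Pp_p(\text{the cluster of $x$ is $A$})\;\E_q\Big[\Big(\frac{1-q}{1-p}\Big)^{\Psi(A,T)}\Big].
\]
Since $(1-q)/(1-p)\ge1+\eps/4$, Lemma~\ref{lem:touch} bounds the last expectation from below by $(1+\eps/16)^{\lfloor c_0s(A,T)\rfloor}\ge\frac12e^{c\,s(A,T)}$. Now sum over $A$.
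\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}

\begin{lemma}\label{lem:radius}
There is $c=c(d)>0$ such that $|\partial S|\ge cR$ for every finite set $S$ that meets all the spheres around $o$ of radius $0,\dots,R$.
\end{lemma}

\begin{proof}
Let $\beta=a/(6d)$ and $\gamma=a\beta/4$, with $a$ as in \ref{F2}. For an interval $I\subset\mathbb Z$, let $b(I)$ count the edges of $\partial S$ whose inner endpoint has its distance from $o$ in $I$. We claim that every $t\in\{0,\dots,R\}$ is the centre of an interval with $b(I)>\gamma|I|$.

Suppose that $t$ is not, and let $w_\ell$ count the vertices of $S$ whose distance from $o$ lies in $[t-\ell,t+\ell]$. Applying \ref{F2} to this set of vertices gives
\[
a\sqrt{w_\ell}\le\gamma(2\ell+1)+d\,(w_{\ell+1}-w_\ell).
\]
If $w_\ell\ge\beta^2(\ell+1)^2$, this yields $w_{\ell+1}\ge w_\ell+3\beta^2(\ell+1)\ge\beta^2(\ell+2)^2$. As $w_0\ge1$, we get $w_\ell\to\infty$, which is absurd. This proves the claim. Some subfamily of these intervals covers $\{0,\dots,R\}$ and covers no integer more than twice, so $2|\partial S|\ge\gamma R$.
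\end{proof}

The case $p=1$ of Theorem~\ref{thm:sharp} is trivial. For $p<1$, take $T=V\setminus B_M$. If $A\subset B_M$ is connected, contains $o$ and reaches distance $R$, then $s(A,T)\ge cR$ by Lemma~\ref{lem:radius}. Apply Proposition~\ref{prop:tilt} and let $M\to\infty$. \qed

\section{Connectors and touching edges}\label{sec:conn}

Fix a finite set $\Lambda\ni o$, and let $\theta_\Lambda(p)=\Pp_p(o\lr V\setminus\Lambda)$, which is a polynomial. No constant below depends on $\Lambda$. From now on, configurations live on the edges that meet $\Lambda$. All vertices connected to $V\setminus\Lambda$, including those of $V\setminus\Lambda$, are regarded as forming a single cluster $V_0$.

We will often use the following consequence of the bounds $\sum_{i\le Y}\binom Qi\le(eQ/Y)^Y$ for $0<Y\le Q$ and $1+\log x\le4x^{1/4}$:
\begin{equation}\label{eq:binom}
\text{a set of size at most $Q$ has at most $\exp(4Q^{1/4}Y^{3/4})$ subsets of size at most $Y$.}
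\end{equation}
For integers $1\le k\le n$, we write $h=h(n,k)=n^{1/4}k^{3/4}$. Note that $h\ge k$.

\subsection{Derivatives count connectors}

\begin{definition}
Let $\omega$ be a configuration with $o\notin V_0$, and let $F$ be a non-empty set of closed edges. Form the multigraph whose vertices are the clusters and whose edges are the elements of $F$. We call $F$ a \emph{connector} of $\omega$ if each of its edges lies on a self-avoiding path of this multigraph from the cluster of $o$ to $V_0$.
\end{definition}

Let $g$ be the indicator of $\{o\lr V\setminus\Lambda\}$, and identify configurations with their sets of open edges. Then
\[
\frac{\theta_\Lambda^{(k)}(p)}{k!}=\sum_{|F|=k}\E_p[\nabla_Fg],\qquad\nabla_Fg(\omega)=\sum_{F'\subset F}(-1)^{|F\setminus F'|}g\big((\omega\setminus F)\cup F'\big).
\]
If $\nabla_Fg(\omega)\ne0$, then each $e\in F$ is pivotal in $(\omega\setminus F)\cup F'$ for some $F'\subset F$, and so $F$ is a connector of $\omega\setminus F$. Hence, for $k\ge1$,
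\begin{equation}\label{eq:deriv}
\frac{|\theta_\Lambda^{(k)}(p)|}{k!}\le2^k\sum_{|F|=k}\Pp_p(F\text{ is a connector of }\omega\setminus F).
\end{equation}
For $p<1$, the sum equals $(1-p)^{-k}$ times the expected number of connectors of size $k$.

A connector $F$ of size $k$ meets $V_0$ and $m\le k$ other clusters, which we number as follows. Let $V_1$ be the cluster of $o$. Given $V_0,\dots,V_j$, choose by a fixed rule a smallest set of edges $\Pi_j$ separating $V_j$ from $V_0\cup\dots\cup V_{j-1}$, and append the endpoints of its edges to a list. Let $V_{j+1}$ be the cluster of the first entry of the list that lies in an unnumbered cluster met by $F$.

Such an entry exists as long as $j<m$. Indeed, an unnumbered cluster met by $F$ lies on a self-avoiding path of the multigraph from $V_1$ to $V_0$. So there is a path of $\G$ between two distinct numbered clusters whose interior is non-empty and lies in unnumbered clusters met by $F$. One of its edges belongs to $\Pi_1\cup\dots\cup\Pi_j$.

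The \emph{touching edges} of $(\omega,F)$ are the edges that join two distinct clusters among $V_0,\dots,V_m$. Let $\tau$ be their number, and set
\[
\Pi=\Pi_1\cup\dots\cup\Pi_m,\qquad N=|\Pi_1|+\dots+|\Pi_m|.
\]
The set $\Pi$ separates any two of these clusters. It contains the touching edges, which include $F$. Thus $k\le\tau\le N$.

\begin{lemma}\label{lem:count}
A configuration has at most $e^{9h}$ connectors with $|F|=k$ and $N=n$.
\end{lemma}

\begin{proof}
The entries that produce $V_2,\dots,V_m$ occur at increasing positions in a list of length $2n$. Given $\omega$, the set of these positions determines the clusters and $\Pi$, and $F$ is a subset of $\Pi$. Apply \eqref{eq:binom} twice.
\end{proof}

\subsection{Connectors have many touching edges}

\begin{lemma}\label{lem:many}
For every $p_1<1$, there is $c_1=c_1(d,\eps,p_1)>0$ such that, for $p\in[p_c+\eps,p_1]$,
\[
\Pp_p(\text{there is a connector with }|F|=k,\ N=n,\ \tau<c_1n)\le e^{6h-c_1n}.
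\]
\end{lemma}

\begin{proof}
Fix a set of $m-1$ positions in $\{1,\dots,2n\}$, where $m\le k$. Reveal $V_0$, then the cluster $V_1$ of $o$, and then the clusters $V_2,\dots,V_m$ of the entries at these positions. Abort if the vertex required is not yet listed, or lies in a cluster already revealed.

Given the previous clusters, with union $T_j$, the configuration on $V\setminus T_j$ is a Bernoulli percolation. By Proposition~\ref{prop:tilt}, the product
\[
\prod_{j=1}^me^{c\,s(V_j,T_j)}(1-p)^{\tau(V_j,T_j)}=e^{cN}(1-p)^\tau,
\]
taken to be $0$ if we abort, has expectation at most $2^k$. Choose $c_1\le c/2$ with $(1-p_1)^{c_1}\ge e^{-c/2}$. On the event $\{N=n,\ \tau<c_1n\}$, the product is at least $e^{c_1n}$. Conclude by Markov's inequality and a union bound over the sets of positions.
\end{proof}

\subsection{Decision trees find few touching edges}

A \emph{decision tree} queries the states of distinct edges one at a time, each edge being a deterministic function of the previous answers. The next lemma is an adaptive version of the argument of Aizenman, Kesten and Newman \cite{AKN87}; see also \cite{GGR88,H20}.

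\begin{lemma}\label{lem:AKN}
Let $p\in(0,1)$ and $k\ge1$, and consider a decision tree making at most $Q$ queries. The probability that there are at most $k+1$ clusters such that at least $t$ queried edges join two distinct ones among them is at most
\[
2\exp\Big(8Q^{1/4}k^{3/4}-\frac{p^2t^2}{128\,Q}\Big).
\]
\end{lemma}

\begin{proof}
Let $e_1,e_2,\dots$ be the queried edges, and let $v_{2i-1},v_{2i}$ be the endpoints of $e_i$. For a deterministic set $I$ of indices, put
\[
M^I=\sum_i(\omega(e_i)-p)\,\mathbf 1\{e_i\text{ meets none of the clusters of the }v_j\text{ with }j\in I,\ j\le2i\}.
\]
Just before the $i$-th query, reveal these clusters together with all the edges that meet them. The indicator then says that $e_i$ is still unrevealed. So $M^I$ is the final value of a martingale with at most $Q$ increments, each bounded by $1$. By Azuma's inequality, $\Pp_p(|M^I|\ge pt/8)\le2\exp(-p^2t^2/(128Q))$.

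On the event in the statement, colour the given clusters red and blue so that at least $t/2$ queried edges join a red cluster to a blue one. Let $I$ consist of the first index at which each red cluster appears in the sequence $(v_j)$, and define $I'$ likewise for blue. The indicator in $M^I$ now says that $e_i$ meets no red cluster, and similarly for $I'$ and $I\cup I'$. Edges that meet both colours are closed, so
\[
M^\varnothing-M^I-M^{I'}+M^{I\cup I'}=\sum_i(\omega(e_i)-p)\,\mathbf 1\{e_i\text{ meets both colours}\}\le-pt/2.
\]
One of the four terms has modulus at least $pt/8$. Take a union bound over all sets of at most $2k$ indices, using \eqref{eq:binom}.
\end{proof}

\section{Searching for the touching edges}\label{sec:search}

The clusters $V_i$ may have volume much larger than $N$, so a decision tree cannot afford to explore them. Instead, we describe their shapes approximately by a few bits, and explore only the parts that this description gets wrong. Encodings of a different kind are used for related counting problems in \cite{EST25,DLRSV26}. In this section, $\kappa$ denotes constants that depend only on $d$ and may change from line to line.

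\begin{proposition}\label{prop:search}
Let $\rho\ge2$ and $1\le k\le n$ be integers, and let $\lambda=|B_\rho|^{-1/8}$. There are two random families $\mathcal T_1,\mathcal T_2$ of decision trees with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The trees of $\mathcal T_1$ make at most $\kappa\rho^4n$ queries, and $\log|\mathcal T_1|\le\kappa\rho^{1/4}(\lambda^{3/4}n+h)$.
\item The trees of $\mathcal T_2$ make at most $\kappa\rho n$ queries, and $\log|\mathcal T_2|\le\kappa\rho^{1/4}(\lambda^{3/4}n+h)+\kappa\rho^{-5/4}n$.
\item Let $F$ be a connector of a configuration $\omega$, with $|F|=k$ and $N\le n$. With probability at least $1/2$, some tree of $\mathcal T_1\cup\mathcal T_2$, run on $\omega$, queries all the edges of $F$ and at least half of the touching edges.
\end{enumerate}
\end{proposition}

Fix $(\omega,F)$ as in (iii), and let $W=V_0\cup\dots\cup V_m$. For $1\le i\le m$, let $S^i$ be the union of the components of $(V,E\setminus\Pi)$ that meet $V_i$. These are disjoint subsets of $\Lambda$, and
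\begin{equation}\label{eq:parts}
S^i\cap W=V_i,\qquad\sum_i|\partial S^i|\le2n.
\end{equation}

\subsection{A random hierarchy}

Let $\rho_j=2^{j-1}\rho$ for $j\ge1$, and assume first that $\G$ is unimodular. Give the vertices independent uniform labels. Let $X_j$ be the maximal set of vertices at mutual distances greater than $2\rho_j$ that is obtained greedily in the order of the labels. This is almost surely well defined, as the degree is bounded. Let $\varphi_j(v)$ be the point of $X_j$ nearest to $v$, with ties broken by the labels. The \emph{level-$j$ ancestor} of $v$ is $\pi_j(v)=\varphi_j\circ\dots\circ\varphi_1(v)$.

The law of this construction is invariant under automorphisms. The map $\varphi_j$ moves vertices by at most $2\rho_j$, and $\pi_j$ moves them by at most $4\rho_j$. The $\rho_j$-balls around the points of $X_j$ are disjoint, so mass transport gives $\Pp(o\in X_j)\le1/|B_{\rho_j}|$. For $S\subset\Lambda$, set
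\[
S_j=\{v\in\Lambda:\pi_j(v)\in S\},\qquad D_j=\{x\in X_j:\text{exactly one of $x$ and $\varphi_{j+1}(x)$ is in }S\}.
\]
An averaging argument in the style of Coulhon and Saloff-Coste \cite{CS93} gives
\begin{equation}\label{eq:avg}
\E|S\triangle S_j|\le5\rho_j|\partial S|,\qquad\E|D_j|\le5\rho_j|\partial S|/|B_{\rho_j}|.
\end{equation}
Indeed, join each $v$ to $\pi_j(v)$ by a uniformly chosen geodesic. By mass transport, a given vertex lies on at most $4\rho_j+1$ of these geodesics on average. The geodesic from a vertex of $S\triangle S_j$ visits the inner endpoint of an edge of $\partial S$, and the first bound follows. For the second, use geodesics from each $x\in X_j$ to $\varphi_{j+1}(x)$.

Choose $J$ with $|B_{\rho_J}|\ge4|\Lambda|$, so that $X_J\cap\Lambda=\varnothing$ with probability at least $3/4$. By \eqref{eq:parts}, \eqref{eq:avg} and Markov's inequality, the following hold with probability at least $1/2$: we have $S^i_J=\varnothing$ for all $i$, and
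\begin{equation}\label{eq:good}
\sum_i|S^i\triangle S^i_j|\le200j^2\rho_jn\quad(j\le J),\qquad\sum_i|D^i_j|\le\frac{200j^2\rho_jn}{|B_{\rho_j}|}\quad(j<J).
\end{equation}
We work on this event from now on. For $S=S^i$ and $v\in\Lambda$, it implies that
\begin{equation}\label{eq:parity}
v\in S_j\iff\#\{l:j\le l<J,\ \pi_l(v)\in D_l\}\text{ is odd}.
\end{equation}

If $\G$ is not unimodular, then some orbit of oriented edges has different in-degree and out-degree. Summing the difference over a finite set $S$ gives $|S|\le|\partial S|$. In this case we take $J=1$ and $S_1=\varnothing$, and both \eqref{eq:good} and \eqref{eq:parity} hold.

\subsection{The search}

We describe a search that knows the hierarchy and can query edges. It can also put yes/no \emph{questions} to an adviser who knows $(\omega,F)$. It comes in two versions, $1$ and $2$. Each has one round for every cluster $V_i$ with $i\ge1$, and this round begins with a vertex $x\in V_i$. In the first round, $x=o$. We describe one round, writing $S=S^i$.

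\paragraph{Estimating $S$}
A \emph{level-$l$ question} asks whether a given point of $X_l$ belongs to $D_l$. It is never repeated within a round. Let $\hat D_l$ be the set of points that have received the answer yes so far in this round. Define $\hat S_j\subset\Lambda$ by \eqref{eq:parity}, with $\hat D_l$ in place of $D_l$.

A vertex $v\in\Lambda$ is \emph{$j$-settled} once we have asked about $\pi_l(v)$ for all $j\le l<J$. It then belongs to $\hat S_j$ if and only if it belongs to $S_j$. \emph{Settled} means $1$-settled. The vertex is \emph{clean} if no $\pi_l(v)$ belongs to $D_l\setminus\hat D_l$. Vertices outside $\Lambda$ count as settled and clean. Settled vertices are clean, clean vertices stay clean, and $\hat S_1$ agrees with $S_1$ at clean vertices.

\paragraph{Pieces}
Let $\Theta=\Theta^i=W\cap(S\triangle S_1)$. The \emph{pieces} are the components of the open subgraph induced on $\Theta$. By \eqref{eq:parts}, no open edge meeting $W$ belongs to $\partial S$. So the piece of $v\in\Theta$ consists of the vertices reached from $v$ by open paths that use no edge of $\partial S_1$.

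To \emph{explore} the piece of a settled vertex $v\in\Theta$, start from $v$. At each vertex visited, query all its edges, \emph{mark} and settle all its neighbours, and continue along the open edges that are not in $\partial\hat S_1$. This visits exactly the piece of $v$. A piece $P$ is \emph{useful} if at least one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $P$ contains an endpoint of an edge of $F$;
\item some vertex in $P$ or adjacent to $P$ is not clean;
\item we are in version $2$ and $|P|\ge\rho^3$.
\end{enumerate}

\paragraph{A round}
Initially, only $x$ and $o$ are marked.
\begin{enumerate}[label=\emph{Step \arabic*.},leftmargin=*]
\item While some $\partial\hat S_j$ contains an edge with an endpoint that is not $j$-settled, take the largest such $j$ and $j$-settle the endpoints of one such edge.
\item Mark the endpoints of the edges of $\partial\hat S_1$.
\item If some marked vertex $v$ has not yet been treated in this step, settle it and ask whether it lies in a useful piece that is unexplored. If it does, explore that piece. In either case, return to Step 1. If all marked vertices have been treated, go to Step 4.
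\item Query all edges at the marked vertices. In version $1$, also run a breadth-first search from each marked vertex along the open edges not in $\partial\hat S_1$. Query all edges at the vertices it visits, and stop it after $\rho^3$ vertices.
\end{enumerate}
Edges already queried are of course not queried again. To begin the next round, go through the marks made so far that have not yet been examined for this purpose. Ask for each whether it lies in one of $V_1,\dots,V_m$ that has not had a round. The first yes provides the next $x$. If there is none, the search ends.

\subsection{The search finds the touching edges}

Consider the end of a round. Call a vertex \emph{wrong} if it belongs to $S\triangle\hat S_1$, and call a piece \emph{reached} if it contains a marked vertex. A reached piece was either explored or found not to be useful. In both cases, all vertices in it or adjacent to it are clean. Note also that a clean vertex of $W$ is wrong if and only if it belongs to $\Theta$.

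\begin{lemma}\label{lem:wrong}
Every wrong vertex of $W$ lies in a reached piece.
\end{lemma}

\begin{proof}
Every vertex of $W$ can be reached from $\{x,o\}\cup(V\setminus\Lambda)$ by a path in $W$ whose edges are open or in $F$, and not in $\partial S$. This is clear for vertices of $V_i$ and $V_0$. Any other $V_l$ lies on a self-avoiding path of the multigraph from $V_1$ to $V_0$, and one of the two parts into which $V_l$ cuts this path avoids $V_i$.

We argue by induction along such a path. Let $u'$ be a wrong vertex on it, and let $u$ be its predecessor, if any. There are three cases in which $u'$ is marked.
\begin{itemize}
\item If $u'$ is the first vertex, then $u'\in\{x,o\}$, since vertices outside $\Lambda$ are not wrong.
\item If $u$ is not wrong, then $uu'\in\partial\hat S_1$.
\item If $u$ is wrong and $uu'\in F$, then the piece of $u$ is reached and satisfies (a), so it was explored.
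\end{itemize}
In these cases $u'$ is clean, so it belongs to $\Theta$ and its piece is reached. In the remaining case, $u$ is wrong and $uu'$ is open. Then $u'$ is adjacent to a reached piece, so it is clean. It therefore belongs to $\Theta$, and to the same piece as $u$.
\end{proof}

Let $e$ be a touching edge that meets $V_i$, so that $e\in\partial S$. If $e\in\partial\hat S_1$, then its endpoints are marked and $e$ is queried. Otherwise exactly one endpoint is wrong, and it lies in a reached piece $P$. The other endpoint is clean and not wrong, so it is not in $\Theta$. The edge $e$ is then queried in each of the following situations.
\begin{itemize}
\item If $e\in F$, then $P$ was explored by (a), and both endpoints of $e$ are marked.
\item If $|P|\ge\rho^3$ in version $2$, then $P$ was explored by (c).
\item If $|P|<\rho^3$ in version $1$, then Step 4 visits all of $P$, because $\hat S_1$ agrees with $S_1$ on $P$ and its neighbours.
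\end{itemize}
In particular, the edges of $F$ that meet $V_i$ are queried and have both endpoints marked. As $F$ connects $V_1,\dots,V_m$ to one another without passing through $V_0$, every one of these clusters has a round, and all of $F$ is queried.

Moreover, a version can miss $e$ only if $e$ has exactly one endpoint in $\Theta^i$. The piece of this endpoint must have at least $\rho^3$ vertices for version $1$ to miss $e$, and fewer than $\rho^3$ for version $2$. Pieces do not depend on the version, so no touching edge is missed by both. Hence \emph{one of the two versions queries all of $F$ and at least half of the touching edges.}

\subsection{Proof of Proposition~\ref{prop:search}}

It remains to count queries and questions. All counts are summed over the rounds. We use \eqref{eq:parts}, \eqref{eq:good} and the bound $|\partial S_j|\le|\partial S|+d\,|S\triangle S_j|$.

\emph{Marks and queries.} Whenever Step 2 is performed, the endpoints of the edges of $\partial\hat S_1$ are settled, so $\partial\hat S_1\subset\partial S_1$. A round thus marks at most $2+2|\partial S_1|+(d+1)|\Theta|$ vertices, and there are at most $\kappa\rho n$ marks in total. Version $2$ makes at most $\kappa\rho n$ queries, and version $1$ at most $\kappa\rho^4n$.

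\emph{Level questions.} Suppose that Step 1 treats an edge of $\partial\hat S_j$. By maximality of $j$, the endpoints of all edges of $\partial\hat S_{j+1}$ are $(j+1)$-settled, so $\partial\hat S_{j+1}\subset\partial S_{j+1}$. Also
\[
\hat S_j\triangle\hat S_{j+1}=\Lambda\cap\pi_j^{-1}(\hat D_j)\subset S_j\triangle S_{j+1}.
\]
So the edge belongs to $\partial S_{j+1}$ or meets $S_j\triangle S_{j+1}$. There are at most $\kappa j^2\rho_jn$ such edges. A level-$l$ question concerns an ancestor either of a marked vertex or of an endpoint of such an edge with $j\le l$. Hence there are at most $Q_l=\kappa l^2\rho_ln$ level-$l$ questions, and by \eqref{eq:good} at most $Y_l=Q_l/|B_{\rho_l}|$ of them are answered yes. Since $|B_{\rho_l}|\ge\max(|B_\rho|,a\rho_l^2)$ by \ref{F2},
\begin{equation}\label{eq:levels}
\sum_lY_l\le\sum_lQ_l^{1/4}Y_l^{3/4}\le\kappa\lambda n\sum_{l\ge1}l^2\rho_l(a\rho_l^2)^{-5/8}\le\kappa\lambda n.
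\end{equation}

\emph{Questions in Step 3.} There are at most $\kappa\rho n$ of them. The sets $S^i$ are disjoint, and so are the sets $S^i_1$. Each vertex therefore belongs to $\Theta^i$ for at most two values of $i$, and (a) accounts for at most $4k$ answers yes. Exploring a piece that satisfies (b) enlarges some $\hat D_l$, so (b) accounts for at most $\kappa\lambda n$, by \eqref{eq:levels}. In version $2$, (c) accounts for at most $\sum_i|\Theta^i|/\rho^3\le\kappa\rho^{-2}n$.

\emph{Questions between rounds.} There are at most $\kappa\rho n$ of them, and at most $k$ are answered yes.

We now dispense with the adviser. For each type of question, prescribe in advance the ranks at which the answer is yes, subject to the bounds above. Run the search with these answers, and stop it if it exceeds the bounds on questions or queries. This is a decision tree. Let $\mathcal T_1$ and $\mathcal T_2$ consist of all the trees obtained in this way from versions $1$ and $2$. They depend on the hierarchy but not on $(\omega,F)$. By \eqref{eq:binom} and \eqref{eq:levels}, their cardinalities are as in (i) and (ii). On the event \eqref{eq:good}, the true answers are among those allowed, which proves (iii). \qed

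\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:local}}\label{sec:proof}

\subsection{Graphs with one large ball}

\begin{proposition}\label{prop:fast}
There is $\rho_*=\rho_*(d,\eps)$ with the following property. For every integer $\rho\ge\rho_*$, there is $C=C(d,\eps,\rho)$ such that, if $|B_\rho|\ge\rho^{48}$, then
\[
|\theta_\Lambda^{(k)}(p)|\le C^k\,k!\qquad\text{for all finite }\Lambda\ni o,\quad k\ge0,\quad p\in[p_c+\eps,1].
\]
\end{proposition}

\begin{proof}
We begin with $p=1$ and $k\ge1$. The sum in \eqref{eq:deriv} counts the sets $F$ of size $k$ that are connectors of the configuration whose only closed edges are those of $F$. For such a set, $N\le\sum_{j\ge1}|\partial V_j|\le2k$. Apply Proposition~\ref{prop:search} with radius $2$ and $n=2k$. For some realisation of the two families, at least half of these sets $F$ are entirely queried by some tree. Such a set is determined by the tree and the answers to its queries. So there are at most $e^{\kappa k}$ sets $F$, and $|\theta_\Lambda^{(k)}(1)|\le C_0^k\,k!$ with $C_0=C_0(d)\ge1$. Thus $|\theta_\Lambda(z)|\le2$ for $|z-1|\le1/(2C_0)$. Cauchy's estimates give the proposition for $p\ge p_1:=1-1/(4C_0)$.

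Now let $p\in[p_c+\eps,p_1]$, and let $c_1=c_1(d,\eps)$ be given by Lemma~\ref{lem:many} for this $p_1$. Let $\mathcal E$ be the event that there is a connector with $|F|=k$, $N=n$ and $\tau\ge c_1n$. Choose one such connector for each configuration in $\mathcal E$, and apply Proposition~\ref{prop:search} with radius $\rho$. By Fubini's theorem, there is a realisation of the families such that, with probability at least $\Pp_p(\mathcal E)/2$, one of their trees queries at least $c_1n/2$ edges that join distinct clusters among at most $k+1$.

We bound this probability by Lemma~\ref{lem:AKN} and a union bound over the trees. We have $p\ge\eps$, and $\lambda\le\rho^{-6}$ by assumption. Fix $\kappa$ as in Proposition~\ref{prop:search} and let $c_2=\eps^2c_1^2/(512\kappa)$. Then
\[
\Pp_p(\mathcal E)\le e^{C'h}\Big[\exp\big((\kappa\rho^{-17/4}-c_2\rho^{-4})n\big)+\exp\big((2\kappa\rho^{-5/4}-c_2\rho^{-1})n\big)\Big],
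\]
where $C'$ depends on $d$ and $\rho$. Choose $\rho_*\ge2$ with $2\kappa\rho_*^{-1/4}\le c_2/2$. Both terms in the bracket then decay exponentially in $n$.

Combining this with Lemmas~\ref{lem:count} and~\ref{lem:many}, we find $c'',C''>0$, depending only on $d$, $\eps$ and $\rho$, such that
\[
\E_p[\text{number of connectors of size }k]\le\sum_{n\ge k}\exp\big(C''n^{1/4}k^{3/4}-c''n\big).
\]
By Young's inequality, $C''n^{1/4}k^{3/4}\le c''n/2+C'''k$, so the sum is at most exponential in $k$. As $p\le p_1$, the proposition follows from \eqref{eq:deriv}.
\end{proof}

Under the hypothesis of Proposition~\ref{prop:fast}, Taylor's formula gives $|\theta_\Lambda|\le2$ on $U_{1/(2C)}(p_c+\eps)$. As $\Lambda\uparrow V$, these polynomials converge to $\theta_\G$ pointwise on $[0,1]$. By Vitali's theorem, they converge on $U_{1/(2C)}(p_c+\eps)$ to a holomorphic extension of $\theta_\G$ that is bounded by $2$.

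\subsection{Uniformity over all graphs}

\begin{proposition}\label{prop:all}
There are $\delta,C>0$, depending only on $d$ and $\eps$, such that for every transitive graph $\G$ of degree $d$ with $p_c(\G)\le1-\eps$, some holomorphic function on $U_\delta(p_c(\G)+\eps)$ is bounded by $C$ and agrees with $\theta_\G$ at the points of $[0,1]$ in its domain.
\end{proposition}

\begin{proof}
Suppose not, and let $\G_n$ be a graph for which the conclusion fails with $\delta=1/n$ and $C=n$. The space of transitive graphs of degree $d$ is compact. So we may assume that $\G_n\to\G$ and $p_c(\G_n)\to p_*\le1-\eps$. By \ref{F1}, $p_c(\G)\le p_*$.

If $\G$ does not have polynomial growth, then $|B_\rho|\ge\rho^{48}$ in $\G$ for some $\rho\ge\rho_*$. The same holds in $\G_n$ for $n$ large, with the same $\rho$. The previous subsection then contradicts the choice of $\G_n$.

If $\G$ has polynomial growth, then so does $\G_n$ for $n$ large, by \ref{F2}. Apply Theorem~\ref{thm:MP} with $p_0=p_*+\eps/2$. The extensions of the functions $\theta_{\G_n}$ are uniformly bounded on a fixed compact neighbourhood of $[p_0,1]$. This again contradicts the choice of $\G_n$.
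\end{proof}

\subsection{Exponential convergence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:all} with $\eps/2$ in place of $\eps$, taking $\delta\le\eps/2$ and $C\ge1$. For $\G$ and $\Hh$ as in the theorem, this provides extensions $f_\G$ and $f_\Hh$ on $U_\delta(p_0-\eps/2)$, both bounded by $C$.

Let $R=R(\G,\Hh)$, which we may assume to be finite. The probability that the cluster of $o$ reaches distance $R$ is the same in the two graphs. By Theorem~\ref{thm:sharp}, applied with $\eps/2$, it exceeds each of $\theta_\G(p)$ and $\theta_\Hh(p)$ by at most $2e^{-cR}$ when $p\in[p_0-\eps/2,1]$. Hence $|f_\G-f_\Hh|\le2e^{-cR}$ on this interval.

For $p\in[p_0,1]$, consider the disc of centre $p$ and radius $\delta$, slit along $[p-\delta,p]$. Seen from any point within distance $\delta/2$ of $p$, the slit has harmonic measure at least some absolute constant $\alpha>0$. The two-constants theorem \cite[Section 4.3]{Ran95} gives
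\[
|f_\G(z)-f_\Hh(z)|\le2C\,e^{-\alpha cR}\qquad\text{for }|z-p|<\delta/2.
\]
These discs cover $U_{\delta/2}(p_0)$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Let $\eps=(p_0-p_c(\G))/2$. If $p_c(\Hh)<1$ and $R(\G,\Hh)$ is large enough, then $\Hh$ has the same degree as $\G$, and $p_c(\Hh)\le p_0-\eps$ by the locality of $p_c$ \cite[Theorem 1.1]{EH23}. So Theorem~\ref{thm:main} applies. The bounds on derivatives follow from Cauchy's estimates.
\end{proof}

\section{The rate of convergence, and the behaviour near $p_c$}\label{sec:opt}

\begin{proof}[Proof of Proposition~\ref{prop:optimal}]
The graph $\Hh_n$ is a tree-like arrangement of $n$-cycles, with two cycles through each vertex. It has girth $n$, so $R(\G,\Hh_n)\ge\lfloor n/2\rfloor-1$. The tree $\G$ is the case $n=\infty$, with bi-infinite lines in place of cycles.

Let $Y_n$ be the number of other vertices of a cycle that are connected to a given vertex within that cycle. For $j\le n-2$, we have $\Pp_p(Y_n=j)=(j+1)p^j(1-p)^2$. So $Y_n$ has the law of $\min(Y_\infty,n-1)$. The cycles met by the cluster of $o$ form two independent Galton--Watson trees with offspring $Y_n$. Thus $1-\theta_{\Hh_n}(p)=x_n^2$, where $x_n$ is the least fixed point in $[0,1]$ of $g_n(y)=\E_p[y^{Y_n}]$.

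For $p\in(1/3,1)$, we have $x:=x_\infty\in(0,1)$. Since $g_n\ge g_\infty$, we have $x_n\ge x$, and so
\[
x_n=g_n(x_n)\ge g_n(x)\ge x+\Pp_p(Y_\infty\ge n)\,x^{n-1}(1-x)\ge x+p^nx^{n-1}(1-x).
\]
Therefore $\theta_\G(p)-\theta_{\Hh_n}(p)=x_n^2-x^2\ge(1-x)(px)^n$.
\end{proof}

Theorem~\ref{thm:main} says nothing about how its constants degenerate as $\eps\to0$. Because of the compactness argument in Proposition~\ref{prop:all}, our proof gives no explicit lower bound on $\delta$. Since $\theta$ is not analytic at $p_c$, one cannot take $\delta>\eps$.

\begin{question}
Does Theorem~\ref{thm:main} hold with $\delta$ a constant multiple of $\eps$, or at least of a power of $\eps$?
\end{question}

\end{document}
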